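\documentclass[10pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[text={6.2in,8.5in},centering]{geometry}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Ssm{\Sigma_{\rm sm}}
\def\Stop{\Sigma_{\rm top}}
\def\scal{{\rm scal}}
\def\co{\colon\thinspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Smooth and topological symmetry groups of links in the four-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The symmetries of an ordered, oriented link with $n$ components determine a subgroup of the Whitten group $\Gamma_n$. Fox and Whitten asked which subgroups occur, and Livingston showed that for links in $S^3$ some do not. We solve the problem for links of $2$--spheres in $S^4$, in the smooth and topological categories at once. For any subgroups $H\subset G\subset\Gamma_n$, there is a smooth link whose homeomorphisms realize exactly $G$ and whose diffeomorphisms realize exactly $H$. The link is Brunnian if $n\ge2$, and its topological type depends only on $G$.
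\end{abstract}

\maketitle

\section{Introduction}

Let $L=(L_1,\ldots,L_n)$ be a {\it $2$--link}: an ordered family of disjoint oriented $2$--spheres, smoothly embedded in $S^4$. A homeomorphism of the pair $(S^4,L)$ can reverse the orientation of $S^4$, permute the components, and reverse some of them. These data form an element of the {\it Whitten group}
\[
\Gamma_n=\Z_2\times\big((\Z_2)^n\rtimes{\mathbb S}_n\big).
\]
The homeomorphisms of the pair give a subgroup $\Stop(L)\subset\Gamma_n$, and the diffeomorphisms give a subgroup $\Ssm(L)\subset\Stop(L)$. We prove that this inclusion is the only restriction on the two groups.
\smallskip

\noindent{\bf Theorem.} {\it For every $n\ge1$ and every subgroup $G\subset\Gamma_n$ there is an $n$--component $2$--link $L_G$ with the following property. For each subgroup $H\subset G$ there are infinitely many smoothly inequivalent $2$--links $L$, all topologically isotopic to $L_G$, such that
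\[
\Stop(L)=G\qquad\text{and}\qquad\Ssm(L)=H.
\]
If $n\ge2$, every proper sublink of each of these links is smoothly trivial.}
\smallskip

For links of circles in $S^3$ there is only one such group. The problem of deciding which subgroups of $\Gamma_n$ occur is due to Fox and Whitten~\cite{Whi}. Livingston~\cite{Liv} found the first obstruction: for $n\ge6$, the permutations realized by orientation preserving symmetries never form the alternating group ${\mathbb A}_n$. The theorem gives a complete answer one dimension higher. Here are three special cases.
\begin{itemize}
\item Every permutation group, including ${\mathbb A}_n$ and ${\mathbb S}_n$, is the symmetry group of a Brunnian $2$--link.
\item There is a $2$--knot that is topologically isotopic to its reverse, its mirror image and its reversed mirror image, but is smoothly isotopic to none of them.
\item For each $n$ there is a $2$--link for which every permutation of the components is realized by a topological isotopy, and only the identity is realized by a smooth one.
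\end{itemize}

Topological obstructions to symmetries of $2$--knots are classical; see~\cite{Fox,Gor,Hil}. Differences between the smooth and topological categories have been found more recently. Miyazawa~\cite{Miy} constructed exotic projective planes in $S^4$, using a degree defined by real Seiberg--Witten theory. A smoothly knotted $2$--sphere with infinite cyclic group is announced in~\cite{OAI}, and exotic Brunnian $2$--links are derived from that work in~\cite{Bru}. Those results concern the existence of exotic embeddings, whereas here two symmetry groups are to be prescribed exactly. We use one computation from~\cite{Miy}. We do not use~\cite{OAI} or~\cite{Bru}.
\smallskip

\noindent{\bf Summary of proof.} Homotopic families of circles in a $4$--manifold are isotopic. Hence a $G$--orbit of conjugacy classes in the group of the unlink is represented by circles that each element of $G$ permutes. No finite group action is needed, and this is why the obstruction of~\cite{Liv} disappears. We tie a fixed $2$--knot along each circle. The new link group contains one conjugacy class of quaternion subgroups $Q_g$ for each $g\in G$. Bass--Serre theory and the fundamental class show that any homeomorphism taking $Q_1$ to $Q_g$ represents the element $g\in\Gamma_n$.

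Next we construct a $2$--knot $S$ that has Miyazawa degree $3$, and whose group becomes cyclic when the fourth power of the meridian is killed. For each $h\in H$, we tie many copies of $S$ along an element of order four in $Q_h$. By surgery theory, only finitely many topological types arise as the number of copies varies. On the other hand, the degree of a suitable finite cover detects the copies tied at one $Q_g$ and ignores all the others. It follows that a diffeomorphism cannot take $Q_1$ to $Q_g$ unless $g\in H$.
\smallskip

\noindent{\bf Outline.} Section~\ref{sec:setting} contains the definitions and the basic operations on links. Section~\ref{sec:knots} presents the three knots from which the links are built in Section~\ref{sec:links}. The topological symmetry groups are found in Section~\ref{sec:top}. Section~\ref{sec:degree} develops the properties of the degree that we need, and Section~\ref{sec:smooth} completes the proof. Section~\ref{sec:questions} lists some questions.
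\smallskip

\noindent{\bf Notational comment.} The sphere $S^4$ always has its standard smooth structure. We write $\Z_2=\{\pm1\}$ in the Whitten group, and $b_i$ denotes a rational Betti number.

\section{The general setting of $2$--links}\label{sec:setting}

The oriented meridians of $L$ form a basis of $H_1(S^4\setminus L)=\Z^n$. Let $W_n$ be the group of signed permutation matrices, so that $\Gamma_n=\Z_2\times W_n$.

\begin{definition}
For a homeomorphism $f$ of $(S^4,L)$, let $[f]=(\eta,\beta)\in\Gamma_n$, where $\eta$ is the degree of $f$ and $\beta$ is its action on $H_1(S^4\setminus L)$. The group $\Stop(L)$ consists of all $[f]$, and $\Ssm(L)$ consists of those for which $f$ is a diffeomorphism.
\end{definition}

The action of $f$ on the oriented components is $\eta\beta$. Thus our coordinates differ from Whitten's by the automorphism $(\eta,\beta)\mapsto(\eta,\eta\beta)$ of $\Gamma_n$, which does not affect the theorem. We write an element $g\in\Gamma_n$ as $(\eta_g,\beta_g)$.

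Let $E(L)$ be the exterior of $L$. Attaching $S^1\times D^3$ to each boundary component gives a closed spin manifold $M(L)$ with the same fundamental group and with $b_2=0$. By uniqueness of normal bundles (see~\cite[Section 9.3]{FQ} for the topological case), a homeomorphism or diffeomorphism of $(S^4,L)$ can be isotoped to a bundle map near $L$. It then induces a homeomorphism or diffeomorphism of $M(L)$ of the same degree.

\subsection{Circle sums}

Let $Z$ and $Z'$ be closed, connected, oriented $4$--manifolds containing oriented circles $c$ and $c'$. A {\it circle sum} $Z''$ is formed by removing tubular neighborhoods of the circles and gluing the boundaries by an orientation reversing bundle map that preserves the direction of the circles.

\begin{lemma}\label{lem:sum}
The group $\pi_1(Z'')$ is the quotient of $\pi_1(Z)*\pi_1(Z')$ by the relation $c=c'$, and $[Z'']=[Z]+[Z']$ in $H_4(\pi_1(Z''))$. If $c'\ne0$ in $H_1(Z';\Q)$, then $b_2(Z'')=b_2(Z)+b_2(Z')$.
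\end{lemma}

\begin{proof}
The first statement is van Kampen's theorem. Gluing $Z\times I$ to $Z'\times I$ along the two neighborhoods gives a cobordism from $Z\sqcup Z'$ to $Z''$ with group $\pi_1(Z'')$, which proves the second. For the third, the Euler characteristic is additive and $b_1(Z'')=b_1(Z)+b_1(Z')-1$.
\end{proof}

\subsection{Tying knots along circles}

Call an embedding $e\co S^1\times D^3\to S^4$ {\it standard} if it extends to a diffeomorphism from $S^1\times D^3\cup D^2\times S^2$ to $S^4$. Its {\it sign} is $1$ if it preserves orientation and $-1$ otherwise.

For a $2$--knot $K$, fix a tubular neighborhood identifying $\partial E(K)$ with $\partial(S^1\times D^3)$ as oriented manifolds, with $S^1$ the oriented meridian. To {\it tie $K$ along} a standard embedding $e$ in the exterior of $L$, replace the image of $e$ with $E(K)$, keeping the orientation of the rest of $S^4$. This is the usual satellite construction. It changes $M(L)$ by a circle sum with $\pm M(K)$ along the meridian of $K$, the sign being that of $e$.

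\begin{lemma}\label{lem:tie}\
\begin{enumerate}
\item Given finitely many conjugacy classes in $\pi_1(E(L))$ and a sign for each, there are disjoint standard embeddings in the interior of $E(L)$ with these cores and signs. The family is unique up to ambient isotopy in $E(L)$.
\item Tying $2$--knots along such a family produces a link in the standard $S^4$. If all the cores are null-homotopic in the exterior of a sublink $L'$, then the smooth type of $L'$ is unchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
Homotopy implies isotopy for closed $1$--manifolds in a $4$--manifold. In particular, every circle in $S^4$ is the core of a standard embedding of either sign. For a given core and sign there are two isotopy classes of tubular neighborhoods. They induce different spin structures on $S^1\times D^3$, so only one is standard. This proves (1).

For (2), apply (1) to $L'$ to move the embeddings into disjoint balls missing $L'$. The operation then becomes a connected sum, away from $L'$, with copies of $E(K)\cup D^2\times S^2=S^4$. Taking $L'$ empty identifies the ambient manifold.
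\end{proof}

\section{Examples: three knots}\label{sec:knots}

\begin{example}\label{ex:T}
Let $T$ be the $3$--twist spun trefoil, and let $Q=\{\pm1,\pm i,\pm j,\pm k\}$ be the quaternion group. By Zeeman~\cite{Zee}, $M(T)$ fibers over the circle with fiber $S^3/Q$. Its group is $N=Q\rtimes\langle t\rangle$, where the meridian $t$ acts with order three. Write $z$ for the central element $-1\in Q$. The elements $t$ and $zt$ are not conjugate in $N$, since their images in $N/\langle t^3\rangle$ have orders $3$ and $6$.

The group $H_3(Q)\cong\Z_8$ is generated by $[S^3/Q]$, and $H_4(Q)=0$. Every automorphism of $Q$ is conjugation by a unit quaternion, and so acts trivially on $H_3(Q)$. The Wang sequence therefore shows that $H_4(N)\cong\Z_8$, generated by $[M(T)]$. By naturality, an automorphism of $N$ that induces the identity on $N/Q$ acts trivially on $H_4(N)$.
\end{example}

\begin{example}\label{ex:R}
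Let $R$ be Fox's $2$--knot~\cite[Example 10]{Fox}, whose group is
\[
B=\langle y,u\mid uyu^{-1}=y^2\rangle=\Z[\tfrac12]\rtimes\langle u\rangle.
\]
The coset $\Z[\frac12]u$ is a single conjugacy class, and we orient $R$ so that $u$ is its meridian.
\end{example}

All finite cyclic covers of $M(T)$ and $M(R)$ have $b_1=1$ and Euler characteristic zero. Hence they have $b_2=0$.

The third knot is obtained by choosing a new meridian in the manifold of a twist spun knot, in the manner of Plotnick~\cite{Plo}. Property (2) below is modeled on Miyazawa's use of a knot whose group becomes cyclic when the square of the meridian is killed. The construction was suggested by the Cappell--Shaneson $s$--cobordism of $S^3/Q$, as studied by Akbulut~\cite{Akb}.

Let $P$ be the $(-2,3,7)$ pretzel knot, let $Y$ be its double branched cover, and let $\tau^2P$ be its $2$--twist spin. By~\cite{Zee}, $M(\tau^2P)$ is the mapping torus of the covering involution of $Y$. It admits an orientation reversing diffeomorphism, so we need not distinguish $P$ from its mirror image.

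\begin{theorem}\label{thm:S}
There is a $2$--knot $S\subset S^4$, with meridian $b$, such that
\begin{enumerate}
\item $M(S)$ is diffeomorphic to $M(\tau^2P)$;
\item the quotient of $\pi_1(E(S))$ by the relation $b^4=1$ is cyclic of order four;
\item the infinite cyclic cover of $E(S)$ is acyclic.
\end{enumerate}
\end{theorem}

\begin{proof}
The knot $P$ is the closure of the $3$--braid $(\sigma_1\sigma_2)^6\sigma_1^{-1}\sigma_2$. Thus it is obtained from the closure of $\sigma_1^{-1}\sigma_2$, an unknot, by $\pm\frac12$ surgery on the braid axis. In the double branched cover of this unknot, the axis lifts to the figure eight knot $J$. Let $E$ be the exterior of $J$, with meridian $\mu$ and longitude $\lambda$. The covering involution $\varphi$ preserves each fiber of the fibration $p\co E\to S^1$, and acts on $\partial E$ as translation by $\lambda/2$. With a suitable orientation of $\lambda$, the surgery slope lifts to $\mu+\lambda$. So $Y$ is the filling of $E$ along $\mu+\lambda$, an integral homology sphere.

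Form the mapping torus
\[
W=(E\times S^1)/\big((x,w)\sim(\varphi(x),-w)\big).
\]
Let $\zeta$ be the class of the $S^1$ factor, which is central in $\pi_1(W)$. The $3$--torus $\partial W$ has homology basis $\mu,\lambda,b$, where $2b=\lambda+\zeta$. For a primitive class $c$, let $W(c)$ be the result of attaching $D^2\times T^2$ so that $c$ bounds the disk. Then $W(\mu+\lambda)=M(\tau^2P)$. Also $W(\mu)$ is the mapping torus of a rotation of $S^3$, so it is $S^1\times S^3$, and $b$ generates its fundamental group.

The map $(x,w)\mapsto(x,wp(x)^{-1})$ is a diffeomorphism of $W$ that fixes $\lambda$ and $b$ and sends $\mu$ to $c=\mu-\zeta$. Consequently
\[
W(c)\cong S^1\times S^3\qquad\text{and}\qquad W(c+2b)=W(\mu+\lambda)=M(\tau^2P),
\]
and $b$ generates $\pi_1(W(c))$.

We now use Gompf's fishtail lemma~\cite[Lemma 2.2]{Gom}. Suppose that a disk in a $4$--manifold meets an embedded $D^2\times S^1\times S^1$ exactly in its boundary, a copy of the last circle factor, and that the framing of the disk differs from the product framing by one twist. The lemma states that the manifold is unchanged if $D^2\times S^1\times S^1$ is reglued so as to add any multiple of that circle to $\partial D^2$.

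Push $b$ along an annulus into a collar of $\partial W$ in $W$. Frame the resulting circle by the collar direction, together with the product framing of $b$ in $\partial W$ twisted once. Surgery on this circle in $W(c)$ gives $S^4$, as does surgery with either framing on a generator of $\pi_1(S^1\times S^3)$. The surgery caps off the annulus to a disk as in Gompf's lemma. Therefore the same surgery on $W(c+2b)$ also gives $S^4$. Let $S$ be its belt sphere. Then $S$ has meridian $b$ and satisfies (1).

In $\pi_1(M(S))$ we have $b^4=\zeta^2\lambda^2=\zeta^2\mu^{-2}$. Imposing $b^4=1$ therefore makes $\mu^2$ central. Since $J$ is a two-bridge knot, its group modulo $\mu^2$ is dihedral. Thus the image of $\pi_1(Y)$ in the quotient is solvable. It is also perfect, and so it is trivial. Since $b$ generates $\pi_1(M(S))/\pi_1(Y)=\Z$, this proves (2).

Finally, the infinite cyclic cover of $E(S)$ is obtained from $Y\times\R$ by removing a neighborhood of a line that meets $Y$ algebraically once. This proves (3).
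\end{proof}

\section{Construction of the links}\label{sec:links}

Fix a subgroup $G\subset\Gamma_n$.

\subsection{An asymmetric word}

Let $F$ be the free group on $x_1,\ldots,x_n$. The group $W_n$ acts on $F$ by permuting and inverting the generators.

\begin{lemma}\label{lem:word}
There is a nontrivial element $a\in F$ with the following properties.
\begin{enumerate}
\item Let $\beta,\beta'\in W_n$. If an automorphism of $F$ acts on $H_1(F)$ by $\beta$ and carries $a$ to a conjugate of $\beta'(a)$, then $\beta=\beta'$.
\item If $n\ge2$, every $\beta(a)$ becomes trivial when any one generator is killed.
\end{enumerate}
\end{lemma}

\begin{proof}
If $n=1$, take $a=x_1$. Otherwise choose an odd integer $m>n$ and consider the lower central quotient $F_m/F_{m+1}$. The action of an automorphism on this free abelian group depends only on its action on $H_1(F)$. Let $\mathcal B$ be the subgroup generated by those $m$--fold commutators of generators in which every $x_i$ occurs. It is a direct sum of nonzero summands, one for each multidegree $(d_1,\ldots,d_n)$ with $d_i\ge1$ and $\sum d_i=m$.

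The action of $W_n$ on $\mathcal B$ is faithful. Indeed, an element acting trivially preserves every multidegree, so it is a diagonal matrix $(\epsilon_i)$, and $\prod\epsilon_i^{d_i}=1$ for every multidegree. Moving one unit from $d_i$ to $d_j$ shows that the $\epsilon_i$ are equal. They equal $1$ because $m$ is odd.

Each nontrivial element of $W_n$ therefore fixes a subgroup of smaller rank, and some element of $\mathcal B$ has trivial stabilizer. Let $a$ be a product of the given commutators and their inverses that represents this element.
\end{proof}

\subsection{A link with symmetry $G$}

Choose a $2$--dimensional spine of a fiber of $T$, and a circle in $E(T)$ that represents $zt$ and misses the spine. Tie $R$ along this circle, with sign $1$, and call the resulting knot $C$. Its exterior contains a regular neighborhood $V$ of the spine, and $\pi_1(V)=Q$. By Lemma~\ref{lem:sum}, all finite cyclic covers of $M(C)$ have $b_2=0$.

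Let $U$ be the unlink formed by one round $2$--sphere at the center of each of $n$ disjoint congruent balls. The complement of the balls is simply connected, and this identifies $\pi_1(E(U))$ with $F$. By the disk theorem, any permutation of the balls by isometries, all of the same orientation type, extends to a diffeomorphism of $S^4$. Hence for each $s\in\Gamma_n$ there is a diffeomorphism $f_s$ of $(S^4,U)$ that has $[f_s]=s$ and acts on $F$ by $\beta_s$, up to conjugation.

For $g\in G$, put $a_g=\beta_g(a)$. Choose disjoint standard embeddings $e_g$ in $E(U)$ with cores $a_g$ and signs $\eta_g$. For $s\in G$, Lemma~\ref{lem:tie} lets us isotope $f_s$ so that
\[
f_s\circ e_g=e_{sg}\qquad\text{for all }g\in G.
\]
Let $L^0$ be obtained by tying $C$ along every $e_g$. Each $f_s$ extends to a diffeomorphism of $(S^4,L^0)$ by the identity maps between the copies of $E(C)$. The exterior of $L^0$ contains disjoint copies $V_g$ of $V$, and $f_s$ restricts to the identity map $V_g\to V_{sg}$.

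The group $\pi$ of $L^0$ is the fundamental group of a tree of groups. There is a central vertex $F$, and for each $g\in G$ there is a branch with two more vertices, copies $N_g$ and $B_g$ of $N$ and $B$. The edge groups are infinite cyclic and impose the relations
\begin{equation}\label{eq:tree}
a_g=t_g,\qquad z_gt_g=u_g.
\end{equation}
The groups $F$ and $B$ have homological dimension at most two. The Mayer--Vietoris sequence and Lemma~\ref{lem:sum} therefore give
\begin{equation}\label{eq:class}
H_4(\pi)=\bigoplus_{g\in G}H_4(N_g)=\bigoplus_{g\in G}\Z_8,\qquad [M(L^0)]=(\eta_g)_{g\in G}.
\end{equation}

\subsection{Changing the smooth type}

Identify $V$ with $V_1$. Let $V(k)$ be the result of tying $S$ along $k$ disjoint standard embeddings of sign $1$ in the interior of $V$, each with core representing $i\in Q$. We choose these so that $V(k+1)$ is obtained from $V(k)$ by tying one more copy. The corresponding embeddings in $V_g$ are standard, since they are images under $f_g$.

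For a function $\nu\co G\to\{0,1,2,\ldots\}$, let $L(\nu)$ be the $2$--link obtained from $L^0$ by replacing each $V_g$ with $V(\nu(g))$.

\begin{theorem}\label{thm:summary}
The links $L(\nu)$ have the following properties.
\begin{enumerate}
\item The group of $L(\nu)$ is $\pi$, and $[M(L(\nu))]=[M(L^0)]$ in $H_4(\pi)$.
\item If $n\ge2$, every proper sublink of $L(\nu)$ is smoothly trivial.
\item If $s\in G$ and $\nu(sg)=\nu(g)$ for all $g$, then $s\in\Ssm(L(\nu))$.
\item There is an infinite set $\mathcal K$ of nonnegative integers such that all the links $L(\nu)$ with $\nu(G)\subset\mathcal K$ are topologically isotopic.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Since $i^4=1$, Theorem~\ref{thm:S}(2) shows that tying $S$ along $i$ does not change the fundamental group. The map $\pi_1(M(S))\to\pi$ factors through $H_1(M(S))=\Z$, so the fundamental class is also unchanged.

(2) By Lemmas~\ref{lem:word} and~\ref{lem:tie}, every proper sublink of $L^0$ is trivial. Its group is free, so the circles along which $S$ is tied, having finite order, are null-homotopic in its exterior. Apply Lemma~\ref{lem:tie} again.

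(3) The diffeomorphism $f_s$ extends by the identity maps $V(\nu(g))\to V(\nu(sg))$.

(4) There is a map $E(S)\to S^1\times D^3$ that is the identity on the boundary. By Theorem~\ref{thm:S}(3), it is a homology equivalence over $\Z[\Z]$. These maps combine to give a map $V(k)\to V$ that is the identity on the boundary, an isomorphism on fundamental groups, and a homology equivalence over $\Z[Q]$. It is thus a homotopy equivalence, and it is simple because ${\rm Wh}(Q)=0$; see~\cite{Oli}.

Topological surgery and the $s$--cobordism theorem hold in dimension four for finite groups~\cite[Sections 7.1 and 11.3]{FQ}. The set $\mathcal S(V,\partial V)$ of such equivalences, up to homeomorphism relative to the boundary, lies in the exact sequence
\[
L_5(\Z[Q])\longrightarrow\mathcal S(V,\partial V)\longrightarrow
H^4(V,\partial V;\Z)\oplus H^2(V,\partial V;\Z_2)\longrightarrow L_4(\Z[Q]).
\]
The odd-dimensional $L$--groups of a finite group are finite~\cite{Wal}. The last map has finite kernel, since the signature detects $H^4(V,\partial V;\Z)=\Z$. Hence $\mathcal S(V,\partial V)$ is finite.

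There is therefore an infinite set $\mathcal K$ such that the manifolds $V(k)$, $k\in\mathcal K$, are homeomorphic relative to their boundaries. Extend these homeomorphisms by the identity. This gives homeomorphisms between the links that preserve the order and all orientations. Every orientation preserving homeomorphism of $S^4$ is isotopic to the identity~\cite{FQ}.
\end{proof}

\section{The case of homeomorphisms}\label{sec:top}

Let $r\co\pi\to F$ be the retraction that kills all the subgroups $Q_g$ and all the elements $y_g$. It sends both $t_g$ and $u_g$ to $a_g$, so it is injective on each edge group in~\eqref{eq:tree}.

\begin{lemma}\label{lem:aut}
The subgroups $Q_g$ are pairwise nonconjugate, and $N_g$ is the normalizer of $Q_g$. Every automorphism $\alpha$ of $\pi$ preserves $\ker r$ and permutes the conjugacy classes of the $Q_g$. If $\alpha(Q_1)=Q_g$, then $\alpha(t_1)\in Q_gt_g$.
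\end{lemma}

\begin{proof}
Let $\pi$ act on the Bass--Serre tree. A nontrivial element of $\ker r$ fixes no edge, and so it fixes at most one vertex. Suppose that a nontrivial element has finite order or is conjugate to its square. Then it lies in $\ker r$ and has translation length zero, so it fixes exactly one vertex. Such elements generate $\ker r$, which is therefore characteristic.

A finite subgroup fixes a vertex, and $F$ and $B$ are torsion free. Thus the $Q_g$ represent the conjugacy classes of maximal finite subgroups. Each fixes only one vertex, which shows that they are pairwise nonconjugate and that the normalizer of $Q_g$ is $N_g$.

Suppose that $\alpha(Q_1)=Q_g$. Then $\alpha(N_1)=N_g$, and $\alpha(t_1)\in Q_gt_g^{\delta}$ with $\delta=\pm1$. We must show that $\delta=1$.

The element $\alpha(y_1)$ fixes a unique vertex $v$. It is an element of infinite order in $\ker r$, so the stabilizer of $v$ is conjugate to some $B_h$. The square of $\alpha(y_1)$ also fixes only $v$. Since $\alpha(u_1)$ conjugates $\alpha(y_1)$ to its square, it fixes $v$. An element of $B$ that conjugates a nontrivial element of $\Z[\frac12]$ to its square lies in $\Z[\frac12]u$. Hence $\alpha(u_1)$ is conjugate to $u_h$.

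We claim that $u_h$ fixes no vertex of type $F$. Otherwise it fixes a shortest path from the vertex $B_h$ to such a vertex. The last two edges of that path meet at a vertex of type $N_h$, and they are of the two types in~\eqref{eq:tree}. It follows that $(zt)^p$ is conjugate to $t^{p'}$ in $N$, where $u_h$ is conjugate to $t_h^{p'}$ in $\pi$. Mapping $N$ to $\Z$ gives $p=p'$. Applying $r$ shows that $a_h$ is conjugate to $a_h^p$ in $F$, so $p=1$. This contradicts Example~\ref{ex:T}.

Now $\alpha(u_1)=\alpha(z_1t_1)$ fixes a vertex of type $N_g$ and a vertex of type $B_h$. If $g\ne h$, the path between them would contain a vertex of type $F$. So $g=h$. Finally, $a_g^\delta=r(\alpha(u_1))$ is conjugate to $a_g$ in the free group $F$, which forces $\delta=1$.
\end{proof}

\begin{theorem}\label{thm:top}
Let $f$ be a homeomorphism of $(S^4,L(\nu))$, and let $g\in G$ be the element for which $f_*(Q_1)$ is conjugate to $Q_g$. Then $[f]=g$. In particular, $\Stop(L(\nu))\subset G$.
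\end{theorem}

\begin{proof}
Write $[f]=(\eta,\beta)$, and choose the induced automorphism $\alpha$ of $\pi$ so that $\alpha(Q_1)=Q_g$. By Lemma~\ref{lem:aut}, $\alpha$ induces an automorphism of $F$ that acts on homology by $\beta$ and sends $a$ to $a_g$. Lemma~\ref{lem:word} gives $\beta=\beta_g$.

The automorphism $\alpha$ permutes the summands of $H_4(\pi)$ in~\eqref{eq:class}. By Lemma~\ref{lem:aut} and Example~\ref{ex:T}, it maps $H_4(N_1)$ to $H_4(N_g)$ by the identity of $\Z_8$. It also multiplies the fundamental class by $\eta$. Comparing the coordinates indexed by $g$, we find $1=\eta\eta_g$ in $\Z_8$. Thus $\eta=\eta_g$.
\end{proof}

\section{The real monopole degree}\label{sec:degree}

The degree in this section is due to Miyazawa~\cite{Miy}, and was extended by Baraglia~\cite{Bar} and by Miyazawa, Park and Taniguchi~\cite{MPT}. For free involutions the equations are those of Nakamura~\cite{Nak}. Gluing formulas appear in~\cite{Bar,Miy,MPT}, and formulas for satellite knots are given by Bohm and Montague~\cite{BM}. We need a formula that applies to finite covers of link manifolds, including the case of necks interchanged by the involution, so we give a proof.

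\subsection{The definition}

A {\it real spin manifold} is a closed spin $4$--manifold $X$, possibly disconnected, with an orientation preserving involution $\iota$ and a lift $\hat\iota$ to the spin structure satisfying $\hat\iota^2=-1$. All metrics will be invariant. The composition of $\hat\iota$ with quaternionic multiplication by $j$ is an antilinear involution of the spinor bundles. Call a spinor {\it real} if it is fixed by this involution. Call an imaginary valued form $\omega$ {\it real} if $\iota^*\omega=-\omega$. The Dirac operator $D$, Clifford multiplication, and the quadratic map $q$ of the Seiberg--Witten equations preserve these conditions. We restrict all three to real spinors and forms. The symbol $\|\cdot\|$ denotes the supremum norm.

Assume that $b_2(X)=0$. The index of $D$ on real spinors equals its complex index on all spinors, which is zero. Fix $p>4$. For a bounded linear operator $A$ from continuous self-dual $2$--forms to $1$--forms of class $L^p_1$, put
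\[
\Phi_A(\phi)=D\phi+A(q(\phi))\cdot\phi.
\]
Choose a smoothing operator $\mathcal F$ of finite rank with $D+\mathcal F$ invertible. Then $(D+\mathcal F)^{-1}\Phi_A$ is a compact perturbation of the identity on the space of continuous positive spinors. If it has no zeros on the boundary of a bounded open set, it has a Leray--Schauder degree there. The absolute value does not depend on $\mathcal F$, and we call it the degree of $\Phi_A$ on that set.

Let $\chi\co X\to[0,1]$ be a smooth invariant function, and suppose that
\begin{equation}\label{eq:coupling}
\chi=1\text{ wherever }\scal<1,\qquad
\|d^+A\omega-\chi\omega\|\le\epsilon\|\omega\|\text{ for all }\omega.
\end{equation}
A zero of $\Phi_A$ is of class $L^p_2$. The Weitzenb\"ock formula gives
\begin{equation}\label{eq:weitz}
\tfrac12\Delta|\phi|^2+\big(\tfrac14\scal+c_1\chi|\phi|^2-c_2\epsilon\|\phi\|^2\big)|\phi|^2\le0,
\end{equation}
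where $\Delta=d^*d$ and $c_1,c_2$ are universal positive constants. Choose $\rho>0$ with $\frac14\min\scal+c_1\rho^2\ge\frac14$, and put $\epsilon=1/(8c_2\rho^2)$. Call $(A,\chi)$ a {\it coupling} if it satisfies~\eqref{eq:coupling} with this $\epsilon$.

If a zero had $\|\phi\|=\rho$, the expression in parentheses in~\eqref{eq:weitz} would be positive near a maximum of $|\phi|$. This contradicts the maximum principle. Couplings form a convex set, so the degree of $\Phi_A$ on the ball of radius $\rho$ is the same for all couplings.

\begin{definition}
This common value is the {\it degree} $d(X)$.
\end{definition}

Since $b_2(X)=0$, the operator $A_0=d^*(d^+d^*)^{-1}$ is defined, and $(A_0,1)$ is a coupling for every $\rho$. Using it, we see that $d(X)$ is independent of $\rho$ and, by homotopy invariance, of the metric. The degree is multiplicative under disjoint union.

When $b_1(X)=0$, Miyazawa's invariant is the absolute degree of the map
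\[
(\xi,\phi)\longmapsto\big(d^+\xi-q(\phi),\ D\phi+\xi\cdot\phi\big),
\]
where $\xi$ is a real coclosed $1$--form. Replacing $\xi$ in the second entry by $(1-t)\xi+tA_0q(\phi)$ does not change the zero set. At $t=1$, the substitution $\xi\mapsto\xi+A_0q(\phi)$ turns the map into the product of an isomorphism and $\Phi_{A_0}$. So his invariant is $d(X)$. We use the following computation; see also~\cite[Theorem 5.1]{KPT}.

\begin{theorem}[{Miyazawa~\cite[Propositions 4.30 and 4.31, Theorem 4.32]{Miy}}]\label{thm:miy}
The double cover of $S^4$ branched over $\tau^2P$, with its covering involution and its unique spin structure, has degree $3$.
\end{theorem}

The choice between $\hat\iota$ and $-\hat\iota$ does not matter, since multiplication by $i$ interchanges the two spaces of real spinors.

\begin{lemma}\label{lem:one}
The degree is odd. It equals $1$ if $X$ has an invariant metric of positive scalar curvature, or if $X$ is a disjoint union of two manifolds interchanged by $\iota$.
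\end{lemma}

\begin{proof}
The map $\Phi_A$ is odd, so the first statement is Borsuk's theorem. If $\scal>0$, rescale so that $\scal\ge1$. Then $(0,0)$ is a coupling, and $\Phi_0$ is linear.

In the last case, real spinors are identified with arbitrary spinors on one of the two manifolds. Choose $\mathcal F$ complex linear. Our map then commutes with multiplication by unit complex numbers, and its finite-dimensional approximations can be chosen to do so. An $S^1$--equivariant self-map of the unit sphere in ${\mathbb C}^m$ has degree one.
\end{proof}

\subsection{Excision}

The second half of the next proof adapts Bauer's method of permuting necks~\cite{Bau}.

\begin{theorem}\label{thm:exc}
Let $X_1=X_1^-\cup X_1^+$ and $X_2=X_2^-\cup X_2^+$ be real spin manifolds, each split into two invariant pieces along a closed $3$--manifold $\mathcal Y$. Assume that the real spin structures agree near the two copies of $\mathcal Y$, and that $\mathcal Y$ has an invariant metric of positive scalar curvature. Put $X_1'=X_1^-\cup X_2^+$ and $X_2'=X_2^-\cup X_1^+$. If all four closed manifolds have $b_2=0$, then
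\[
d(X_1)\,d(X_2)=d(X_1')\,d(X_2').
\]
\end{theorem}

\begin{proof}
Scale the metric on $\mathcal Y$ so that $\scal\ge1$. Extend it to the four pieces as a product near their boundaries. Fix $\rho$ and $\epsilon$ as above; they remain valid when cylinders of any length are inserted between the pieces.

{\it Step 1: couplings with compact support.} Let $\mathcal P$ be one of the pieces, and let $\widehat{\mathcal P}$ be obtained by attaching a half-infinite cylinder. For the moment we allow forms that are not real. We claim that the forms $d^+\xi$, with $\xi$ smooth and compactly supported, are dense in the space $C_0$ of continuous self-dual forms vanishing at infinity.

A functional that annihilates them is a self-dual form $\omega$, with finite measures as coefficients, such that $d^*\omega=0$. It is smooth and harmonic. It is integrable, so interior estimates show that it is bounded, and hence it lies in $L^2$. The $L^2$ harmonic $2$--forms on $\widehat{\mathcal P}$ are isomorphic to the image of $H^2(\mathcal P,\partial\mathcal P;\R)\to H^2(\mathcal P;\R)$, by~\cite[Proposition 4.9]{APS}. This map factors through $H^2(X_1;\R)$ or $H^2(X_2;\R)$, so it is zero. The claim follows from the Hahn--Banach theorem.

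Choose an invariant cutoff function $\chi_{\mathcal P}$ of compact support that equals $1$ on $\mathcal P$. Since $d^+$ has surjective symbol, there is a properly supported operator $A'$ of order $-1$ such that $1-d^+A'$ is smoothing. The operator $\omega\mapsto(1-d^+A')(\chi_{\mathcal P}\omega)$ is compact from continuous forms on the support of $\chi_{\mathcal P}$ to $C_0$. It can therefore be approximated in norm by operators of finite rank. By the claim, it is within $\epsilon$ of an operator $d^+A''$, where $A''$ has finite rank and takes values in smooth compactly supported forms.

Put $A_{\mathcal P}=\frac12(1-\iota^*)(A'\chi_{\mathcal P}+A'')$. On real forms it satisfies
\[
\|d^+A_{\mathcal P}\omega-\chi_{\mathcal P}\omega\|\le\epsilon\|\omega\|.
\]
Its values are supported in a fixed compact set and depend only on the restriction of $\omega$ to that set.

{\it Step 2: rotating the necks.} Join the pieces by cylinders so long that each has a middle portion $\mathcal Y\times[-\ell,\ell]$ missing these compact sets. The sums of the four operators $A_{\mathcal P}$ and of the four functions $\chi_{\mathcal P}$ define couplings on both $X=X_1\sqcup X_2$ and $X'=X_1'\sqcup X_2'$. Let $\Phi$ and $\Phi'$ be the corresponding maps.

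On the two middle portions, a spinor on $X$ or $X'$ is a pair $(\phi_1,\phi_2)$, where $\phi_i$ lies on the cylinder attached to $X_i^-$. Put $\mathcal J(\phi_1,\phi_2)=(\phi_2,-\phi_1)$. Choose a smooth function $\vartheta(t)$ equal to $0$ for $t\le-1$ and to $\pi/2$ for $t\ge1$. Define an isomorphism $\mathcal U$ from real spinors on $X$ to real spinors on $X'$ by $\exp(\vartheta\mathcal J)$ on the middle portions. Extend it by $-1$ over the side containing $X_1^+$, and by $1$ over the other three sides. It commutes with the cubic terms, so
\[
\mathcal U^{-1}\Phi'\mathcal U=\Phi+d\vartheta\cdot\mathcal J.
\]

Let $\phi$ be a zero of $\Phi+\kappa\,d\vartheta\cdot\mathcal J$, where $0\le\kappa\le1$. On $\mathcal Y\times[-\ell,\ell]$, the pair $\exp(\kappa\vartheta\mathcal J)\phi$ satisfies the ordinary Dirac equation. Hence $\psi=|\phi_1|^2+|\phi_2|^2$ satisfies $\Delta\psi+\frac12\psi\le0$ there, and the maximum principle gives
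\[
\psi\le2\|\phi\|^2\,\frac{\cosh(t/\sqrt2)}{\cosh(\ell/\sqrt2)}.
\]
Take $\ell$ so large that the right side is at most $\frac14\|\phi\|^2$ for $|t|\le2$. Then $|\phi|$ attains its maximum outside this region, at a point near which~\eqref{eq:weitz} holds. So $\|\phi\|\ne\rho$. Moreover $\|\mathcal U\phi\|=\|\phi\|$.

By the first conclusion, $\Phi$ and $\mathcal U^{-1}\Phi'\mathcal U$ have the same degree on the ball of radius $\rho$. By the second, that ball contains the same zeros of $\mathcal U^{-1}\Phi'\mathcal U$ as the preimage under $\mathcal U$ of the corresponding ball for $X'$. Therefore $d(X)=d(X')$.
\end{proof}

\subsection{Free involutions}

Let $Z$ be a closed connected spin $4$--manifold, and let $\theta\co\pi_1(Z)\to\Z_4$ be a homomorphism. Let $X_\theta$ be the double cover determined by $\theta$ mod $2$. It is a real spin manifold, as follows. Pull the spin bundle back to the principal $\Z_4$--cover, let $\tau$ be the generator of the deck group, and divide by $-\tau^2$. The quotient is a spin bundle over $X_\theta$, on which $\tau$ acts with square $-1$.

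When $b_2(X_\theta)=0$, write $d(Z,\theta)=d(X_\theta)$. The orientation and the spin structure of $Z$ are suppressed in this notation.

\begin{corollary}\label{cor:sum}
Let $Z''$ be a circle sum of $Z$ and $Z'$. A spin structure and a homomorphism $\theta$ on $Z''$ induce the same data on $Z$ and $Z'$, and
\[
d(Z'',\theta)=d(Z,\theta)\,d(Z',\theta)
\]
whenever all three degrees are defined.
\end{corollary}

\begin{proof}
Spin structures and $\Z_4$--covers on $S^1\times S^2$ extend over $S^1\times D^3$. Apply Theorem~\ref{thm:exc} to the double covers of $Z$ and $Z'$, split along the preimage of $S^1\times S^2$. Regluing gives the double covers of $Z''$ and of $S^1\times S^3$. The latter has positive scalar curvature.
\end{proof}

The first part of the next result also follows from~\cite[Theorem 1.8]{MPT} and its proof.

\begin{corollary}\label{cor:three}
For any orientation and spin structure, $d(M(S),\theta)=3$ if $\theta$ is onto. If $Z'$ is a finite cyclic cover of $M(S)$ and $\theta\co\pi_1(Z')\to\Z_4$ is not onto, then $d(Z',\theta)=1$.
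\end{corollary}

\begin{proof}
The finite cyclic covers of $M(S)$ fiber over the circle with fiber $Y$, so they have $b_2=0$. The second statement is then a case of Lemma~\ref{lem:one}.

For the first, identify $M(S)$ with $M(\tau^2P)$. Then $X_\theta=\widetilde E\cup S^1\times D^3$, where $\widetilde E$ is the double cover of $E(\tau^2P)$. The involution rotates the circle factor of $\partial\widetilde E$ through half a turn. Its lift has square $-1$ exactly when the spin structure extends over $D^2\times S^2$. So the real spin structure on $\widetilde E$ extends to the double branched cover. Apply Theorem~\ref{thm:exc} to $X_\theta$ and to $S^4=S^1\times D^3\cup D^2\times S^2$ with its linear involution. Regluing gives the double branched cover and $S^1\times S^3$. The result follows from Theorem~\ref{thm:miy} and Lemma~\ref{lem:one}. It holds for both orientations because $M(S)$ has an orientation reversing diffeomorphism.
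\end{proof}

\section{The case of diffeomorphisms}\label{sec:smooth}

\subsection{A cover that detects one quaternion subgroup}

Write $i_g$ for the copy of $i$ in $Q_g$.

\begin{lemma}\label{lem:cover}
There are a subgroup $\Lambda\subset\pi$ of finite index and a homomorphism $\theta\co\Lambda\to\Z_4$ such that
\begin{enumerate}
\item $i_1\in\Lambda$, and $\theta(i_1)$ is odd;
\item for $g\ne1$, every conjugate of $Q_g$ in $\pi$ lies in $\ker\theta$;
\item the cover of $M(L^0)$ corresponding to $\theta^{-1}(2\Z_4)$ has $b_2=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By M.~Hall's theorem~\cite{Hal}, $a$ belongs to a basis of some subgroup $F'\subset F$ of finite index. Let $M'$ be the cover of $M(L^0)$ with group $\pi'=r^{-1}(F')$. It is obtained from a connected sum of copies of $S^1\times S^3$, with group $F'$, by circle sums with finite cyclic covers of $\pm M(C)$. One of these is the copy of $M(C)$ that carries $N_1$, attached along $a$.

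Thus $M'$ is obtained from $M(T)$ by two circle sums. One is with $M(R)$, along $z_1t_1=u_1$. The other is along $t_1=a$, with the manifold $Z_0$ formed from all the remaining pieces. Define
\[
\psi\co\pi'\longrightarrow N/\langle t^3\rangle
\]
as follows. On $N_1$ it is the quotient map. On $B_1$ it kills $y_1$ and sends $u_1$ to $zt$. On $\pi_1(Z_0)$ it is $r$ followed by the map that sends $a$ to $t$ and kills the rest of the basis of $F'$. These definitions agree on the two edge groups. Put $\Lambda=\psi^{-1}(\langle i\rangle)$, and let $\theta\co\Lambda\to\langle i\rangle\cong\Z_4$ be the restriction of $\psi$. Property (1) is immediate.

A conjugate of $Q_g$ is a finite subgroup of $\pi'$, so it is conjugate in $\pi'$ into $N_1$, $B_1$ or $\pi_1(Z_0)$. If $g\ne1$, only the last is possible. There $\psi$ factors through a free group. This proves (2).

Consider the cover corresponding to $\ker\psi$. Over $M(T)$ lies a single $S^3$--bundle over $S^1$. Over $M(R)$ lie copies of its six-fold cyclic cover. Over $Z_0$ lie copies of a three-fold cover, which is again formed from a connected sum of copies of $S^1\times S^3$ by circle sums with cyclic covers of $\pm M(C)$. All these pieces have $b_2=0$, by Lemma~\ref{lem:sum}. In each piece lying over $M(R)$ or $Z_0$, the preimage of the attaching circle is connected and is nonzero in rational homology. The whole cover is therefore an iterated circle sum, and it has $b_2=0$ by Lemma~\ref{lem:sum}. Property (3) follows by transfer.
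\end{proof}

\subsection{Proof of the main theorem}

Let $\mathcal K$ be the set in Theorem~\ref{thm:summary}, and let $k_0$ be its least element. Define $L_G=L(\nu)$ for the constant function $\nu=k_0$. Given a subgroup $H\subset G$ and $k\in\mathcal K$, define $L_{H,k}=L(\nu)$ for
\[
\nu(g)=\begin{cases}k&\text{if }g\in H,\\ k_0&\text{if }g\notin H.\end{cases}
\]
By Theorems~\ref{thm:summary} and~\ref{thm:top}, $\Stop(L_G)=G$. The link $L_{H,k}$ is topologically isotopic to $L_G$, so $\Stop(L_{H,k})=G$ as well. Its proper sublinks are trivial, and $H\subset\Ssm(L_{H,k})$. It remains to prove that $\Ssm(L_{H,k})\subset H$ for large $k$, and that infinitely many smooth types occur.

Let $\Lambda'\subset\pi$ be any subgroup of finite index, and let $\theta'\co\Lambda'\to\Z_4$ be a homomorphism. Write $Z_k(\Lambda')$ and $Z(\Lambda')$ for the corresponding covers of $M(L_{H,k})$ and $M(L_G)$. The manifold $M(L_{H,k})$ is obtained from $M(L_G)$ by circle sums with $\pm M(S)$ along a family $\mathcal C$ of circles, with $k-k_0$ circles representing $i_h$ for each $h\in H$.

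Each map $\pi_1(M(S))\to\pi$ factors through $\Z$. So $Z_k(\Lambda')$ is obtained from $Z(\Lambda')$ by one circle sum for each component $c$ of the preimage of $\mathcal C$. If $c$ covers its image $m$ times, the summand is the $m$--fold cyclic cover of $\pm M(S)$. By Lemma~\ref{lem:sum}, the two covers have the same $b_2$. This holds for every $\Lambda'$, so $d(Z_k(\Lambda'),\theta')$ is defined exactly when $d(Z(\Lambda'),\theta')$ is.

Here $m$ divides $4$, and $c$ represents an element of order $4/m$. If $\theta'(c)$ is odd, then $m=1$. Corollaries~\ref{cor:sum} and~\ref{cor:three} now give, for corresponding spin structures,
\begin{equation}\label{eq:count}
d(Z_k(\Lambda'),\theta')=3^{e}\,d(Z(\Lambda'),\theta'),
\end{equation}
where $e$ is the number of components $c$ with $\theta'(c)$ odd.

Apply this to the pair $(\Lambda,\theta)$ of Lemma~\ref{lem:cover}. The degrees are defined, by part (3) of that lemma and the same comparison of Betti numbers for $L^0$ and $L_G$. Since $1\in H$, part (1) gives $e\ge k-k_0$. Degrees are odd, and hence nonzero, so
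\begin{equation}\label{eq:lower}
d(Z_k(\Lambda),\theta)\ge3^{k-k_0}.
\end{equation}

Let $w$ be the index of $\Lambda$. For a $2$--link $L$, let $d_w(L)$ be the largest defined value of $d(Z,\theta')$, taken over all connected $w$--fold covers $Z$ of $M(L)$, all orientations and spin structures, and all $\theta'$. Put $d_w(L)=0$ if none is defined. There are only finitely many choices, so this is a finite smooth invariant of $L$. By~\eqref{eq:lower}, $d_w(L_{H,k})\to\infty$. Thus the links $L_{H,k}$ with $k$ large represent infinitely many smooth types.

Finally, let $f$ be a diffeomorphism of $(S^4,L_{H,k})$ with $[f]=g\notin H$, and let $\alpha$ be the induced automorphism of $\pi$. Put $\Lambda'=\alpha(\Lambda)$ and $\theta'=\theta\circ\alpha^{-1}$. Then $f$ induces a diffeomorphism $Z_k(\Lambda)\to Z_k(\Lambda')$. Use it to transport the orientation and the spin structure, so that
\[
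d(Z_k(\Lambda'),\theta')=d(Z_k(\Lambda),\theta).
\]
By Theorem~\ref{thm:top}, $\alpha(Q_1)$ is conjugate to $Q_g$. So for $h\in H$, the subgroup $\alpha^{-1}(Q_h)$ is conjugate to some $Q_{g'}$ with $g'\ne1$. By Lemma~\ref{lem:cover}(2), every conjugate of $i_h$ lies in $\ker\theta'$. Hence $e=0$ in~\eqref{eq:count}, and
\[
3^{k-k_0}\le d(Z_k(\Lambda'),\theta')=d(Z(\Lambda'),\theta')\le d_w(L_G).
\]
The right side does not depend on $k$. Therefore $\Ssm(L_{H,k})=H$ for all sufficiently large $k\in\mathcal K$. This completes the proof. \qed

\section{Questions}\label{sec:questions}

\begin{enumerate}
\item Taking $G=\Gamma_n$ gives one topological link type whose smooth representatives realize every subgroup of $\Gamma_n$. Does the unlink have this property? Our argument requires elements of order four in the link group.
\item The diffeomorphisms $f_s$ are not claimed to form a group. Which subgroups of $\Gamma_n$ are induced by finite groups acting smoothly on a pair $(S^4,L)$?
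\item Which pairs $H\subset G$ occur for ribbon $2$--links?
\end{enumerate}

\end{document}
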